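\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title{Unavoidable cycle lengths in graphs and hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A set of integers is unavoidable if every graph of sufficiently large average degree has a cycle whose length lies in the set. We determine all unavoidable sets: a set is unavoidable if and only if its even members form an infinite sequence $\sigma_1<\sigma_2<\cdots$ with $\sigma_{i+1}\le C^{\sigma_i}$ for some constant $C$. Liu and Montgomery, answering a question of Erd\H{o}s, had shown that $\sigma_{i+1}\le \exp(\sigma_i^{1/10})$ suffices. For Berge cycles in $r$-uniform hypergraphs with $r\ge 3$, we prove the same characterization with no restriction on parity.

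Both results come from a theorem on consecutive lengths. For every $r$-uniform hypergraph of large average degree $d$ there is an integer $a\geq 3$ such that all lengths from $a$ to $d^{ca/r}$ occur (all even ones, if $r=2$), where $c>0$ is an absolute constant. For each $r$, this is sharp up to the constant in the exponent. The proof is self-contained and uses random walks in place of sublinear expanders.
\end{abstract}

\section{Introduction}
Which cycle lengths are forced by a large average degree? No single length is, because there are dense graphs of large girth. One therefore looks for patterns in the set of cycle lengths, and the most useful pattern has been a long run of consecutive values.

Verstra\"ete \cite{V00}, building on the work of Bondy and Simonovits \cite{BS}, proved that a graph of average degree $d$ has cycles of $\Omega(d)$ consecutive even lengths. Sudakov and Verstra\"ete \cite{SV} raised this to $\Omega(d^{\lfloor (g-1)/2\rfloor})$ for graphs of girth $g$. For hypergraphs, a {\it Berge cycle of length $\ell$} consists of distinct vertices $v_1,\dots,v_\ell$ and distinct edges $e_1,\dots,e_\ell$ with $v_i,v_{i+1}\in e_i$, indices taken modulo $\ell$. We write {\it $r$-graph} for $r$-uniform hypergraph. Jiang and Ma settled a conjecture from \cite{V16} by showing that the parity restriction disappears when $r\ge3$ (see \cite{JMY} for a version for linear cycles).

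\begin{theorem}[Jiang and Ma \cite{JM}]\label{thm:JM}
For each $r\ge 3$ there is a constant $C_r$ such that average degree at least $C_rk^{r-1}$ in an $r$-graph forces Berge cycles of $k$ consecutive lengths.
\end{theorem}

In these results the run may be short compared with its first term, so it may miss any prescribed sparse set. Call a set $\Sigma\subseteq\{3,4,\dots\}$ {\it unavoidable for $r$-graphs} if every $r$-graph of sufficiently large average degree has a Berge cycle with length in $\Sigma$. For graphs, Bollob\'as \cite{B77} proved that each infinite arithmetic progression containing an even number is unavoidable. Erd\H{o}s asked whether a set of density zero can be unavoidable, and in particular whether the powers of two are (see \cite{E97,LM}). Verstra\"ete \cite{V05} answered the first question affirmatively. The second was answered by the following theorem, whose proof develops the theory of sublinear expanders.

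\begin{theorem}[Liu and Montgomery \cite{LM}]\label{thm:LM}
If a graph has sufficiently large average degree $d$, then for some $\ell\ge d/(10\log^{12}d)$ it has cycles of all even lengths in $[\log^8\ell,\ell]$.
\end{theorem}

They deduced that an increasing sequence of even integers with $\sigma_{i+1}\le\exp(\sigma_i^{1/10})$ is unavoidable for graphs. Our main result gives an interval whose right end is exponential in its left end, in every uniformity.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $r\ge2$, and let $\CH$ be an $r$-graph with average degree $d\ge d_0(r)$. Then there is an integer $a\ge 3$ such that $\CH$ has a Berge cycle of every length in $[a,d^{ca/r}]$ if $r\ge3$, and a cycle of every even length in this interval if $r=2$.
\end{theorem}

\noindent Hypergraphs of large girth show that $d^{ca/r}$ cannot be replaced by $(4r^2d)^{a}+2$; see Proposition \ref{prop:girth}. Unlike Theorem \ref{thm:LM}, we do not guarantee that the right end is at least $d^{1-o(1)}$. What we gain is the correct relation between the two ends, and this determines the unavoidable sets completely.

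\begin{theorem}\label{thm:char}
Let $\Sigma\subseteq\{3,4,\dots\}$. List as $\sigma_1<\sigma_2<\cdots$ all members of $\Sigma$ if $r\ge3$, and the even members of $\Sigma$ if $r=2$. Then $\Sigma$ is unavoidable for $r$-graphs if and only if this sequence is infinite and there is a constant $C$ with $\sigma_{i+1}\le C^{\sigma_i}$ for all $i$.
\end{theorem}

For example, a large constant average degree forces a cycle whose length is one of the towers $2^2,2^{2^2},2^{2^{2^2}},\dots$. For $r\ge3$ it also forces a Berge cycle of prime length, and one whose length is a power of three.

A hypergraph is {\it linear} if no two edges share two vertices. Nearly all of our work goes into the following case, to which Theorem \ref{thm:main} is reduced by the argument of \cite{JM}.

\begin{theorem}\label{thm:linear}
There is a constant $c_0>0$ such that the following holds for all large $d$. Let $\CH$ be a bipartite graph or a linear $3$-graph with minimum degree at least $d$. Then there is an even integer $a\ge4$ such that $\CH$ has a Berge cycle of every even length in $[a,d^{c_0a}]$, and of every length in this interval if $\CH$ is a $3$-graph.
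\end{theorem}

We briefly describe the method. In a finite hypergraph, the probability that a random walk ends at a given vertex cannot decay exponentially forever. We find a root $o$ and a length $t$ at which the decay first fails for a substantial family of walks. Each end vertex of this family is reached from $o$ in many nearly disjoint ways. Recursive thresholds of this kind go back to Faudree and Simonovits \cite{FS}; see also \cite{CJL}. We locate $t$ by a counting argument of Golod--Shafarevich type, in the form used by Rosenfeld \cite{R}, so the degree we need does not depend on $t$.

Next we run a random zigzag, which repeatedly descends along one walk of the family and climbs along another. The depths of the descents follow the ruler sequence $0,1,0,2,0,1,0,3,\dots$, and this makes the zigzag nearly self-avoiding for exponentially many steps. Finally we join two of its points to $o$ by paths of adjustable length. As in \cite{GL,JM}, odd lengths come from turning around inside an edge.

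Section 2 constructs the family of walks. Section 3 proves Theorem \ref{thm:linear}. Theorems \ref{thm:main} and \ref{thm:char} are derived in Sections 4 and 5, and Section 6 lists two problems. We have not tried to optimize constants.

\section{Preliminaries}
\subsection{Notation}
In Sections 2 and 3, $\CH$ is as in Theorem \ref{thm:linear}. We work in its incidence graph, whose {\it nodes} are the vertices and the edges of $\CH$. Each incidence has length $1/2$, so cycles of length $\ell$ in the incidence graph are Berge cycles of length $\ell$.

A {\it walk} of integer length $l$ is a sequence of nodes $W=(x_0,x_{1/2},x_1,\dots,x_l)$, where $x_{i-1/2}$ is an edge containing the distinct vertices $x_{i-1}$ and $x_i$. The node $x_u$ is at {\it position} $u$, and $W[0,u]$ is the initial part ending there. {\it Subwalks} begin and end at integer positions. A walk is a {\it path} if its nodes are distinct.

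The {\it random walk} moves from a vertex to a uniformly chosen edge containing it, and then to a uniformly chosen other vertex of that edge. Let $\omega(W)$ be the probability that the random walk started at $x_0$ follows $W$. As $\CH$ is linear, a step arrives at any given vertex with probability at most $1/d$.

Put $\eta=10^{-10}$, let $t_0$ be a sufficiently large absolute constant, and set
\[
K=d^{1/(t_0+200)},\qquad \theta_l=K^{-l}(2Kl)^{-100}\quad(l\ge1).
\]
We assume that $K$ is large in terms of $t_0$. A term $o(1)$ tends to $0$ as $K\to\infty$, uniformly in all other parameters. Note that $\theta_l\ge1/d$ for $l\le t_0$, that $\theta_l/\theta_{l+1}\ge K$ for all $l$, that $\theta_l/\theta_{l+1}\le 3K$ for $l\ge100$, and that
\begin{equation}\label{eq:theta}
\frac{\theta_i\theta_j}{\theta_{i+j}}\le (K\min\{i,j\})^{-100}.
\end{equation}

\subsection{Critical walks}
We classify walks by induction on their length. Walks of length $0$ are {\it light}. A walk of length $l\ge1$ is {\it admissible} if all its shorter subwalks are light. Let $A_l(x,z)$ be the sum of $\omega(W)$ over the admissible paths $W$ of length $l$ from $x$ to $z$. Such a path is {\it light} if $A_l(x,z)\le\theta_l$, and {\it critical} otherwise. No other walk is light or critical. Thus the light walks of length $l$ from $x$ to $z$ always have total probability at most $\theta_l$. Since $A_l(x,z)\le1/d$, critical walks have length greater than $t_0$.

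\begin{lemma}\label{lem:critical}
There are a vertex $o$ and an integer $t>t_0$ such that the random walk of length $t$ from $o$ is critical with probability at least $e^{-3\eta t}$.
\end{lemma}
\begin{proof}
Suppose not. Then the random walk of length $l$ from any vertex is critical with probability at most $(1-\eta)^{2l}$. If an admissible walk of length $l$ is not a path, then $l\ge 2$, and $x_0=x_l$ or $x_{1/2}=x_{l-1/2}$. In both cases $x_l\in x_{1/2}$. Conditioning on the first step, we see that such walks from a given vertex have total probability at most $3\theta_{l-1}$.

Fix a vertex, and let $g_N$ be the probability that the random walk of length $N$ from it is light. We show by induction that $g_N\ge(1-\eta)g_{N-1}$. Suppose that the first $N-1$ steps form a light walk but the whole walk is not light. Then its shortest final subwalk that is not light is admissible. If this subwalk has length $l$, then it follows a light walk of length $N-l$, and $g_{N-l}\le(1-\eta)^{1-l}g_{N-1}$ by induction. Hence
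\[
g_{N-1}-g_N\le g_{N-1}\Big(\sum_{l>t_0}(1-\eta)^{l}+\sum_{l\ge2}3\theta_{l-1}(1-\eta)^{1-l}\Big)\le\eta g_{N-1}.
\]
So $g_N\ge(1-\eta)^N$ for all $N$. For large $N$ this contradicts $g_N\le|V(\CH)|\theta_N$.
\end{proof}

Fix such $o$ and $t$, and put $Q=Kt$. Let $\CW$ be the set of critical walks of length $t$ from $o$, and let $\rho\ge e^{-3\eta t}$ be its total probability. Let $\mu$ be the law of the random walk conditioned to lie in $\CW$, and let $\nu$ be the law of its last vertex. Every $w$ in the support of $\nu$ satisfies
\begin{equation}\label{eq:nu}
\nu(w)=A_t(o,w)/\rho>\theta_t/\rho .
\end{equation}
For a walk $X$ of length $i\le t$ from $o$, let $\rho(X)$ be the probability that its random continuation to length $t$ lies in $\CW$. A sample from $\mu$ begins with $X$ with probability $\mu(X):=\omega(X)\rho(X)/\rho$. For $i\ge1$ define
\[
\phi(X)=\theta_i\,\rho(X)/\rho .
\]
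For $W\in\CW$ we abbreviate $\rho_i=\rho(W[0,i])$ and $\phi_i=\phi(W[0,i])$. In particular $\rho_0=\rho$ and $\rho_t=1$.

\begin{lemma}\label{lem:estimates}
Let $W=(x_0,\dots,x_t)$ have law $\mu$. Let $z$ be a vertex, let $\nu(w)>0$ and $\beta>0$, and let $X$ be a walk of length $i$ with $1\le i<t$ and $\mu(X)>0$. Then, for integers $l$,
\begin{itemize}
\item[(a)] $\PP(x_l=z\mid x_t=w)\le(K\min\{l,t-l\})^{-100}$ if $1\le l<t$;
\item[(b)] $\PP(x_l=z,\ \phi_l\le\beta)\le3K\beta$ if $1\le l\le t$;
\item[(c)] $\PP(x_t=w\mid W[0,i]=X)\le(K\min\{i,t-i\})^{-100}\,\nu(w)/\phi(X)$;
\item[(d)] $\PP(x_l=z,\ \phi_l\le\beta\mid W[0,i]=X)\le(K\min\{i,l-i\})^{-100}\,\beta/\phi(X)$ if $i<l\le t$.
\end{itemize}
\end{lemma}
\begin{proof}
All proper subwalks of $W$ are light. So the probability in (a) is at most $\theta_l\theta_{t-l}/A_t(o,w)\le\theta_l\theta_{t-l}/\theta_t$.

In (b), each possible initial part $Y$ of length $l$ contributes at most $\omega(Y)\beta/\theta_l$. The sum of these $\omega(Y)$ is at most $\theta_l$ if $l<t$. If $l=t$, conditioning on the first step bounds it by $\theta_{t-1}\le3K\theta_t$.

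By \eqref{eq:nu}, the probability in (c) is at most
\[
\frac{\theta_{t-i}}{\rho(X)}=\frac{\theta_i\theta_{t-i}}{\rho\,\phi(X)}\le\frac{\theta_i\theta_{t-i}}{\theta_t}\cdot\frac{\nu(w)}{\phi(X)}.
\]
In (d), each possible continuation $Y$ of length $l-i$ contributes $\omega(Y)\rho(XY)/\rho(X)\le\omega(Y)\theta_i\beta/(\theta_l\phi(X))$, and the sum of these $\omega(Y)$ is at most $\theta_{l-i}$. Now apply \eqref{eq:theta}.
\end{proof}

An edge at position $l\pm1/2$ contains $x_l$ and has at most three vertices. So (a), (b) and (d) also hold with $x_{l\pm1/2}$ in place of $x_l$ and an edge in place of $z$, at the cost of a factor $3$.

We need three more terms. A walk $W\in\CW$ is {\it typical} if $\rho_i\ge Q^{-10}\max\{\rho_0,\rho_{i-1}\}$ for $1\le i\le t$. An integer $1\le i<t$ is {\it regular} for $W$ if $\phi_l\le\phi_i$ for all $l>i$. If $\CH$ is a $3$-graph and $h$ is a non-integer position, then $W[0,h]$ can be followed by two vertices. We call $h$ {\it unbalanced} for $W$ if one of them has conditional probability greater than $2/3$ under $\mu$.

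\begin{lemma}\label{lem:typical}
A walk with law $\mu$ is typical with probability at least $1-Q^{-9}$. The expected number of irregular integers is at most $2t/\log K$, and the expected number of unbalanced positions is at most $60\eta t$.
\end{lemma}
\begin{proof}
The formula for $\mu(X)$ gives $\EE(\rho_i/\rho_l)\le1$ for $i<l$. The first assertion follows from Markov's inequality and $2tQ^{-10}\le Q^{-9}$.

If $i$ is irregular, then $\rho_l/\rho_i>K^{l-i}$ for some $l>i$. Going greedily from left to right, we can cover the irregular integers by disjoint intervals $[i,l)$ of this kind. So their number, multiplied by $\log K$, is at most
\[
\sum_{i=1}^t\log_+\frac{\rho_i}{\rho_{i-1}}=\log\frac1\rho+\sum_{i=1}^t\log_+\frac{\rho_{i-1}}{\rho_i},
\]
where $\log_+x=\max\{\log x,0\}\le x$. The expectation of the right side is at most $3\eta t+t\le 2t$.

The relative entropy of $\mu$ with respect to the random walk is $\log(1/\rho)\le3\eta t$. Expand it by the chain rule over all positions. Every term is nonnegative, and by Pinsker's inequality the choice following an unbalanced position contributes at least $1/18$. This gives the last assertion.
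\end{proof}

We use two ways of replacing a walk in $\CW$ by a random one. To {\it bridge} is to sample from $\mu$ conditioned on having the same last vertex $w$. The result is a {\it bridge to $w$}, and the positions strictly between $0$ and $t$ are {\it renewed}. To {\it branch at $h$} is to sample from $\mu$ conditioned on having the same initial part up to position $h$, and this renews the positions greater than $h$. Both operations are reversible with respect to $\mu$. When we branch at a non-integer $h$, we call the position $h+1/2$ {\it special}.

\begin{lemma}\label{lem:spread}
Consider bridging, or branching at some $h\in[t/10,t/5]$. There are numbers $s_u$, one for each renewed position $u$ that is not special, such that $\sum_u\sqrt{s_u}\le1/K$ and the following holds for every old walk and every node $z$. The probability that the new walk has $z$ at position $u$, and in the case of branching also has $\lceil h\rceil$ regular, is at most $s_u$.
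\end{lemma}
\begin{proof}
For bridging use Lemma \ref{lem:estimates}(a). For branching, condition on the initial part $X$ of length $\lceil h\rceil$ of the new walk and use Lemma \ref{lem:estimates}(d) with $\beta=\phi(X)$. In both cases we may take each $s_u$ of the form $3(Kj/10)^{-100}$, with each integer $j\ge1$ used at most six times.
\end{proof}

This lemma will always be combined with $\min\{s,s'\}\le\sqrt{ss'}$. For instance, two independent bridges to $w$ share a node other than $o$ and $w$ with probability at most $\sum_{u,u'}\min\{s_u,s_{u'}\}\le K^{-2}$.

\subsection{Stems and arms}
Since $t>t_0$ and $K$ are large, every $W\in\CW$ satisfies
\begin{equation}\label{eq:high}
\phi_l\le K^{-l}e^{3\eta t}\le K^{-0.45t}\qquad\text{for } l\ge t/2,
\end{equation}
and every typical $W$ satisfies
\begin{equation}\label{eq:low}
\phi_l\ge\theta_lQ^{-10}\ge K^{-0.22t}\qquad\text{for } 1\le l\le t/5+1.
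\end{equation}
Let $K^{-0.45t}\le\beta\le K^{-0.25t}$. For $W\in\CW$, let $i\ge1$ be the least integer such that $\phi_l\le\beta$ for all $l\ge i$. By \eqref{eq:high}, $i\le\lceil t/2\rceil$. We call $W[0,i]$ the {\it $\beta$-stem} of $W$, and the part from position $i$ to position $t$ its {\it $\beta$-arm}. If $W$ has law $\mu$, then Lemma \ref{lem:estimates}(b) gives, for every node $z$,
\begin{equation}\label{eq:arm}
\PP(z\text{ lies on the $\beta$-arm of }W)\le9Kt\beta\le Q^2\beta .
\end{equation}
Call a $\beta$-stem $X$ {\it fair} if its length is at least $t/5$, if $\phi(X)\ge Q^{-11}\beta$, and if the probability that $X$ is the $\beta$-stem of $W$ is at least $Q^{-10}\mu(X)$.

\begin{lemma}\label{lem:fair}
Let $W$ have law $\mu$. Its $\beta$-stem is fair with probability at least $1-2Q^{-9}$. Conditionally on any fair $\beta$-stem, for all vertices $w,z$ and all integers $l\ge3t/4$,
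\[
\PP(x_t=w)\le Q^{-70}\nu(w)/\beta\qquad\text{and}\qquad\PP(x_l=z)\le Q^{-70}.
\]
\end{lemma}
\begin{proof}
If $W$ is typical, then its stem has length $i>t/5$ by \eqref{eq:low}. Also $\phi_{i-1}>\beta$, so $\phi_i\ge\beta/(3KQ^{10})\ge Q^{-11}\beta$. The last condition for fairness fails with probability at most $Q^{-10}\sum_X\mu(X)\le tQ^{-10}$. This proves the first assertion.

For fair $X$, the probability of an event given that the stem is $X$ is at most $Q^{10}$ times its probability given that $W$ begins with $X$. Both bounds now follow from Lemma \ref{lem:estimates}(c) and (d), because $Q^{21}(Q/5)^{-100}\le Q^{-70}$.
\end{proof}

\section{Consecutive lengths in graphs and linear $3$-graphs}
This section proves Theorem \ref{thm:linear}. Let
\[
S=\big\lfloor (t/15)\log_2K\big\rfloor,\qquad m=2^S,\qquad\beta_s=8^sK^{-0.45t}\quad(0\le s\le S).
\]
Then $\beta_S\le K^{-0.25t}$ and $3(S+1)\le Q$. Write $v(j)$ for the exponent of $2$ in a positive integer $j$.

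We define the random {\it zigzag} as follows. Choose $w_0$ according to $\nu$. For $j=1,\dots,m$ in turn, let $W_j$ be a bridge to $w_{j-1}$, and let $X_j$ be its $\beta_{v(j)}$-stem. Sample $W_j'$ from $\mu$ conditioned on having $\beta_{v(j)}$-stem $X_j$, and let $w_j$ be its last vertex. Then
\[
w_0,\ W_1,\ X_1,\ W_1',\ w_1,\ W_2,\ X_2,\ W_2',\ w_2,\ \dots
\]
is a Markov chain in which each $W_j$ and $W'_j$ has law $\mu$ and each $w_j$ has law $\nu$. The {\it piece} $V_j$ is the union of the $\beta_{v(j)}$-arms of $W_j$ and $W_j'$. It is a connected subgraph of the incidence graph, it contains $w_{j-1}$ and $w_j$, and it has total length at most $2t$. Put
\[
Z=\bigcup_jV_j,\qquad Z_k^-=\{w_k\}\cup\bigcup_{j\le k}V_j,\qquad Z_k^+=\{w_k\}\cup\bigcup_{j>k}V_j .
\]
We say that $k$ is a {\it cut index} if $w_k$ is the only common node of $Z_k^-$ and $Z_k^+$.

\begin{lemma}\label{lem:zigzag}
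Fix $0\le k\le m$.
\begin{itemize}
\item[(i)] Let $Y$ be a further bridge to $w_k$, independent of the zigzag given $w_k$. With probability $1-o(1)$, no node of $Y$ at a position in $[t/10,t)$ lies in $Z$.
\item[(ii)] With probability $1-o(1)$, $k$ is a cut index.
\end{itemize}
\end{lemma}
\begin{proof}
Let $F$ be the event that $X_j$ is fair for all $j$ with $|j-k|\le2^{v(j)+1}$. There are at most $3(S+1)\le Q$ such $j$, so $\PP(F)=1-o(1)$. We note that a piece or a walk has at most $4t+2\le Q$ nodes.

Suppose that $X_j$ is fair and $q>j$. The piece $V_q$ depends on $X_j$, and on the variables before $X_j$, only through $w_j$. By Lemma \ref{lem:fair} and \eqref{eq:arm}, every node $z$ satisfies
\begin{equation}\label{eq:key}
\PP(z\in V_q\mid X_j\text{ and all earlier variables})\le\frac{Q^{-70}}{\beta_{v(j)}}\,\PP(z\in V_q)\le2Q^{-68}\,8^{v(q)-v(j)} .
\end{equation}
The same bound holds for $q<j$, with later variables in place of earlier ones.

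Now let $p\le k<q$ with $q-p\ge2$, and choose $j$ with $p<j<q$ to maximize $v(j)$. Neither of $j\pm2^{v(j)}$ lies strictly between $p$ and $q$. Hence $q-p\le2^{v(j)+1}$, and $X_j$ is fair on $F$. Applying \eqref{eq:key} in whichever direction gives the better bound, we obtain
\begin{equation}\label{eq:pair}
\PP(F,\ V_p\cap V_q\ne\emptyset)\le Q^{-60}\,\frac{8^{\min\{v(p),v(q)\}}}{(q-p)^3}.
\end{equation}
The same argument with $q=k+1$, and with $Y$ in the role of the later variables, shows that for $p<k$,
\begin{equation}\label{eq:bridge}
\PP(F,\ V_p\cap Y\ne\emptyset)\le Q^{-60}\,\frac{8^{v(p)}}{(k+1-p)^3}.
\end{equation}

(i) Let $Y^*$ be the set of nodes of $Y$ at positions in $[t/10,t)$. By symmetry it suffices to consider $Z_k^-$, and we may assume $k\ge1$. Given $w_k$, the walks $Y$ and $W_k'$ are independent bridges, so $Y^*$ meets $W_k'$ with probability at most $K^{-2}$.

\medskip
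{\bf Claim.} If $U$ is $W_k$, or one fixed piece $V_p$ with $p<k$, then $\PP(F,\ U\cap Y^*\ne\emptyset)\le Q^{-60}$.

\medskip
{\it Proof.} Given the zigzag, any node appears in $Y$ at a position in $[t/10,\lceil t/2\rceil]$ with probability at most $Q^{-68}$, by Lemma \ref{lem:estimates}(a). The rest of $Y^*$ lies on the $\beta_0$-arm of $Y$. Given a fair $X_k$ and all earlier variables, which determine $U$, this arm contains any given node with probability at most $Q^{-68}$, exactly as in \eqref{eq:key}. Sum over the nodes of $U$. \qed

\medskip
For each $s\le S$, list the indices $p<k$ with $v(p)=s$ in decreasing order as $p_0,p_1,\dots$. Then $k+1-p_y\ge2^sy$. We use the Claim for $W_k$ and for $p_0$, and \eqref{eq:bridge} for $p_y$ with $y\ge1$. The total is at most $Q^{-60}\big(1+(S+1)(1+\sum_{y\ge1}y^{-3})\big)=o(1)$. This proves (i).

(ii) We may assume $0<k<m$. For given $s$ and $y$, there are at most $y$ pairs $p\le k<q$ of multiples of $2^s$ with $q-p=2^sy$. So the sum of \eqref{eq:pair} over all pairs is at most $Q^{-60}(S+1)\sum_{y\geq 1}y^{-2}=o(1)$.

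It remains to compare $V_k$ with $V_{k+1}$. On $F$, their four arms use only positions at least $t/5$. Given $w_k$, the walk $W_{k+1}$ is a bridge independent of $Z_k^-$. By (i), its arm meets $V_k$ outside $w_k$ with probability $o(1)$. The same holds for the arm of $W_k'$ and $V_{k+1}$. Finally, the arms of $W_k$ and $W_{k+1}'$ are separated in the chain by both $X_k$ and $X_{k+1}$. Apply \eqref{eq:key} with $\{j,q\}=\{k,k+1\}$ and $v(j)\ge v(q)$. It shows that these two arms meet with probability $o(1)$.
\end{proof}

We next join the zigzag to the root. Let $\Lambda$ be the set of integers in $[161t,179t]$, keeping only the even ones if $\CH$ is a graph. For each $\lambda\in\Lambda$ fix positions $h_1,\dots,h_{100}$, each within $1$ of $t-\lambda/200$, such that
\[
\sum_{j=1}^{100}2(t-h_j)=\lambda .
\]
We take them all to be integers, except that $h_1$ is a non-integer when $\lambda$ is odd. All of them lie in $[t/10,t/5]$.

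Given the zigzag, a {\it $(k,\lambda)$-trial} is the following random sequence of walks. Let $Y_0$ be a new bridge to $w_k$. For $j=1,\dots,100$, obtain $Y_{2j-1}$ from $Y_{2j-2}$ by branching at $h_j$, and obtain $Y_{2j}$ from $Y_{2j-1}$ by bridging. The {\it route} of the trial starts at $w_k$, goes down $Y_0$ to position $h_1$, up $Y_1$ to its end, down $Y_2$ to position $h_2$, and so on, and finally goes down $Y_{200}$ to $o$. Its length is $\lambda+t$.

The trial is {\it regular} if $\lceil h_j\rceil$ is regular for both $Y_{2j-2}$ and $Y_{2j-1}$, for every $j$. It {\it succeeds} if it is regular and its route is a path meeting $Z$ only in $w_k$. We say that $\lambda$ is {\it available at $k$} if the conditional probability of success, given the zigzag, is at least $1/4$.

\begin{lemma}\label{lem:trial}
Fix $0\le k\le m$. With probability at least $1-10^{-4}$, all but at most $t$ members of $\Lambda$ are available at $k$.
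\end{lemma}
\begin{proof}
Fix $\lambda$. Until further notice, probabilities refer to both the zigzag and the trial, so each $Y_j$ has law $\mu$. Call the trial {\it stuck} if $\lambda$ is odd and $Y_0,Y_1$ have the same vertex at the special position $h_1+1/2$.

\medskip
{\bf Claim 1.} The probability that the trial is regular and not stuck, but its route is not a path, is $o(1)$.

\medskip
{\it Proof.} After leaving $Y_0$, the route uses only nodes at renewed positions, followed by $o$. Each $Y_j$ is a path starting at $o$. So if the route is not a path, then for some $q\geq 1$ a node $z$ at a renewed position $u'$ of $Y_q$ occurs in an earlier walk. Let $Y_p$ be the last such walk, and let $u$ be the position of $z$ in it. Then $u$ is renewed in the passage from $Y_p$ to $Y_{p+1}$. Indeed, if $p+1<q$ then $z\notin Y_{p+1}$, and if $p+1=q$ then $z$ occurs only once in $Y_q$.

Fix $p,q,u,u'$. Let $s$ and $s'$ be the numbers which Lemma \ref{lem:spread} assigns to $u$ and $u'$ in these two passages, taking the value $1$ for the special position. Conditioning on $Y_0,\dots,Y_{q-1}$ bounds the probability of this coincidence in a regular trial by $s'$. By reversibility, conditioning on $Y_{p+1},\dots,Y_{200}$ bounds it by $s$. If both positions are special, then the trial is stuck. The sum of $\min\{s,s'\}$ over all other choices is at most $(200/K)^2+400/K$. \qed

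\medskip
{\bf Claim 2.} The route meets $Z$ outside $w_k$ with probability $o(1)$.

\medskip
{\it Proof.} Lemma \ref{lem:zigzag}(i) handles the part on $Y_0$. Let $X=Y_0[0,\lceil h_1\rceil]$. Given $X$, the walks $Y_1,\dots,Y_{200}$ are independent of the zigzag, and the zigzag depends on $X$ only through $w_k$. By Lemma \ref{lem:estimates}(c) and \eqref{eq:arm}, every node $z$ satisfies
\[
\PP(z\in Z\mid X)\le\frac{\PP(z\in Z)}{\phi(X)}\le\frac{2Q^2}{\phi(X)}\sum_{s=0}^S2^{S-s}\beta_s\le\frac{4Q^2K^{-0.25t}}{\phi(X)}.
\]
By \eqref{eq:low}, $\phi(X)\ge K^{-0.22t}$ with probability $1-o(1)$. For such $X$, the probability that one of $Y_1,\dots,Y_{200}$ meets $Z$ is at most $Q^4K^{-0.03t}=o(1)$. \qed

\medskip
Let $B_\lambda$ be the event that the trial is irregular, or $\lambda$ is odd and $h_1$ is unbalanced for $Y_0$, or one of the events in the two claims occurs. Given the zigzag, the probability that the trial is stuck while $h_1$ is not unbalanced for $Y_0$ is at most $2/3$. Thus $\lambda$ is available whenever the conditional probability of $B_\lambda$ is at most $1/12$. By Markov's inequality, $\lambda$ is unavailable with probability at most $12\,\PP(B_\lambda)$.

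For each $j$, a given value of $\lceil h_j\rceil$ arises from at most $1000$ values of $\lambda$. Hence, by Lemma \ref{lem:typical}, the expected number of unavailable $\lambda$ is at most
\[
12\Big(200\cdot1000\cdot\frac{2t}{\log K}+1000\cdot60\eta t+o(1)t\Big)\le10^{-4}t .
\]
Another application of Markov's inequality completes the proof.
\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{thm:linear}.}
Call a piece $V_j$ {\it good} if
\begin{itemize}
\item $j-1$ and $j$ are cut indices;
\item at each of $j-1$ and $j$, at most $t$ members of $\Lambda$ are unavailable; and
\item no node of $W_j'$ at a position at least $\lceil3t/4\rceil$ lies on $W_j$.
\end{itemize}
By Lemmas \ref{lem:zigzag}, \ref{lem:trial} and \ref{lem:fair}, each piece is good with probability greater than $0.99$. Fix a zigzag in which at most $m/100$ pieces are not good.

Let $P$ be a path in $Z$ from $w_0$ to $w_m$, and let $L$ be its length. If $k$ is a cut index, then $P$ passes through $w_k$, staying in $Z_k^-$ before it and in $Z_k^+$ after it. So for a good piece $V_j$, the incidences of $P$ lying in $V_j$ form a subpath $P_j$ from $w_{j-1}$ to $w_j$, and different $P_j$ share no incidence. By the third condition, the last part of $W_j'$ is a pendant path in $V_j$ that avoids $w_{j-1}$. Hence $P_j$ has length between $t/5$ and $2t$. It follows that $L\ge mt/6$, and that the paths $P_j$ cover $P$ except for a total length of at most $2tm/100\le0.12L$.

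Let $T$ be an integer with $400t\le T\le K^{t/15}$, even if $\CH$ is a graph. We find a Berge cycle of length $T$. Put $D_0=T-342t$. Since $K^{t/15}\le2m$, we have $58t\le D_0\le L/2$. Identify $P$ with the real interval $[0,L]$. As $2\cdot0.12L<L/2$, there is an $x\in[0,L-D_0]$ such that each of $x$ and $x+D_0$ lies on some $P_j$. Let $w_k$ and $w_{k'}$ be the first vertices of these two subpaths. Their distance $D$ along $P$ satisfies $|D-D_0|\le2t$. Therefore
\[
N:=T-D-2t\in[338t,342t].
\]
If $\CH$ is a bipartite graph, then $w_k$ and $w_{k'}$ lie in the same class, because both are ends of walks of length $t$ from $o$. In that case $D$ and $N$ are even.

There are at least $7t$ even integers $\lambda\in[163t,177t]$, and for each of them $\lambda'=N-\lambda$ belongs to $\Lambda$. So we may choose such a $\lambda$ with $\lambda$ available at $k$ and $\lambda'$ available at $k'$. Run a $(k,\lambda)$-trial and a $(k',\lambda')$-trial independently. Both succeed with probability at least $1/16$.

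Each interior node of either route sits at a position renewed by one of the $201$ operations of its trial, where we count the choice of $Y_0$ as a bridging. Only the second trial can have a special position. By Lemma \ref{lem:spread} and independence, the probability that both trials are regular and their routes share an interior node is at most $(201/K)^2+201/K<1/16$. Hence some outcome has two successful trials whose routes meet only in $o$. Together with the part of $P$ between $w_k$ and $w_{k'}$, they form a cycle of length
\[
D+(\lambda+t)+(\lambda'+t)=T .
\]
The theorem follows with $a=400t$ and $c_0=1/(6000(t_0+200))$. \qed

\section{The proof of Theorem \ref{thm:main}}
We use the standard fact that a hypergraph with $n$ vertices and at least $kn$ edges has a subhypergraph of minimum degree at least $k$. A graph of average degree $d$ thus has a bipartite subgraph of minimum degree at least $d/4$, and the case $r=2$ follows from Theorem \ref{thm:linear}. For $r\ge3$ we follow the reduction of Jiang and Ma \cite[Section 4]{JM}, and include the short proof of the version we need.

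\begin{lemma}\label{lem:reduce}
Let $r\ge3$ and $k\ge 2$, and let $\CH$ be an $r$-graph. Then either $\CH$ has Berge cycles of all lengths $3,\dots,k+1$, or there are at least $|\CH|/k$ distinct $(r-1)$-sets which can be assigned to distinct edges containing them.
\end{lemma}
\begin{proof}
While some $(r-1)$-set lies in at least one and at most $k$ remaining edges, assign it to one of them and delete all of them. If no edge survives, we have the second outcome.

Otherwise let $U$ be an $(r-2)$-subset of a surviving edge, and let $u\in U$. The pairs $xy$ for which $U\cup\{x,y\}$ survives form a graph of minimum degree at least $k+1$. This graph has a path $y_1\dots y_{k+2}$. For $3\le\ell\le k+1$, the vertices $u,y_2,\dots,y_\ell$ and the edges $U\cup\{y_i,y_{i+1}\}$ with $1\le i\le\ell$ form a Berge cycle of length $\ell$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:main} for $r\ge3$.}
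Let $\CH$ have $n$ vertices, and put $k=\lfloor d^{1/r}\rfloor$. Apply Lemma \ref{lem:reduce} in uniformities $r,r-1,\dots,3$, each time to the family of sets produced by the previous application. A Berge cycle in any of these families gives one of the same length in $\CH$. If the first outcome ever occurs, we are done with $a=3$.

Otherwise we obtain at least $dn/(rk^{r-2})\ge k^2n/r$ triples, lying in distinct edges of $\CH$, with a marked pair in each triple and all marked pairs distinct. Put each vertex in a set $U$ independently with probability $1/2$. Keep the triples whose marked pair is in $U$ and whose third vertex is not. For some choice of $U$ this leaves a $3$-graph $\CG$ with at least $k^2n/(8r)\ge6kn$ edges. Each pair inside $U$ lies in at most one edge of $\CG$. Call an edge of $\CG$ {\it flexible} if it contains a pair lying in at least three edges of $\CG$.

\medskip
{\bf Case 1.} At least half of the edges are not flexible.

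\medskip
Each such edge shares a pair with at most two other edges. So a third of them form a linear $3$-graph, which has a subhypergraph of minimum degree at least $k$. Theorem \ref{thm:linear} gives all lengths in $[a,k^{c_0a}]$ for some $a$.

\medskip
{\bf Case 2.} At least half of the edges are flexible.

\medskip
Their marked pairs form a graph with a bipartite subgraph of minimum degree at least $k$. By Theorem \ref{thm:linear}, it has cycles of all even lengths in $[a,k^{c_0a}]$ for some even $a$. Each such cycle $u_1\dots u_\ell$ gives a Berge cycle of length $\ell$ in $\CG$. Let $u_1u_2w$ be the edge with marked pair $u_1u_2$. By symmetry we may assume that $u_1w$ lies in at least three edges. One of them is $u_1wz$ with $z\notin\{u_2,u_\ell\}$, and it is not used by the Berge cycle. Using it to insert $w$ between $u_1$ and $u_2$, we get a Berge cycle of length $\ell+1$.

\medskip
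In both cases $\CH$ has Berge cycles of all lengths in $[a,k^{c_0a}]$. Since $k\ge d^{1/(2r)}$, we may take $c=c_0/2$. \qed

\section{Unavoidable sets}
The following standard construction shows that Theorem \ref{thm:main} is sharp.

\begin{proposition}\label{prop:girth}
For all integers $r,d\ge2$ and $g\ge3$ there is an $r$-graph with average degree at least $d$ and $(4r^2d)^g$ vertices that has no Berge cycle with length in $[3,g]$. If $r=2$, it may be taken bipartite.
\end{proposition}
\begin{proof}
Let $n=(4r^2d)^g$, and choose each $r$-set independently with probability $p=2dn/\binom nr$. The expected number of Berge cycles of length $\ell$ is at most $\big(np\binom{n-2}{r-2}\big)^\ell\le(4r^2d)^\ell$. Summed over $\ell\le g$, this is at most $2n\le dn$. So for some outcome, deleting an edge from each short cycle leaves at least $dn$ edges. If $r=2$, pass to a bipartite subgraph with at least half of the edges.
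\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:char}.}
Suppose that the sequence is infinite and $\sigma_{i+1}\le C^{\sigma_i}$ for all $i$. Let $\CH$ have average degree $d\ge d_0(r)$, where $d^{c/r}\ge\max\{C,\sigma_1\}$, and take $a$ from Theorem \ref{thm:main}. Let $\sigma_i$ be the first term that is at least $a$. Either $i=1$, or $\sigma_i\le C^{\sigma_{i-1}}\le C^a$. In both cases $\sigma_i\in[a,d^{ca/r}]$, so $\CH$ has a Berge cycle of length $\sigma_i$.

Conversely, suppose that the condition fails, and let $d\geq 2$ be any integer. Then there is a $g\ge3$ such that no term of the sequence lies in $(g,(4r^2d)^g]$. The $r$-graph from Proposition \ref{prop:girth} has average degree at least $d$ and no Berge cycle with length in $\Sigma$. \qed

\section{Future work}
\subsection{The constant in the exponent}
Our constant $c$ is very small. The Moore bound and the theorem of Sudakov and Verstra\"ete \cite{SV} suggest a natural target for graphs.

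\begin{problem}
Is there a constant $c'>0$ such that every graph of large average degree $d$ has, for some integer $k\ge2$, cycles of all even lengths in $[2k,(c'd)^{k-1}]$?
\end{problem}

\subsection{Small degrees}
Large degree enters our proof mainly through Lemma \ref{lem:spread}, which makes two walks separate at once where they join. With minimum degree three one can only expect them to separate after a bounded number of steps.

\begin{problem}
Is there an $\varepsilon>0$ such that every graph with minimum degree at least three and sufficiently large girth $g$ has, for some $a\ge g$, cycles of all even lengths in $[a,(1+\varepsilon)^a]$?
\end{problem}

\noindent A positive answer would prove, for graphs of large girth, the conjecture of Erd\H{o}s and Gy\'arf\'as \cite{E97} that minimum degree three forces a cycle whose length is a power of two.

\end{document}
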